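\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bfL}{\mathbf{L}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Av}{Av}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

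\begin{document}

\title[Large $N$ duality for rational homology spheres]{Dehn surgery, Gromov--Witten invariants, and large $N$ duality for rational homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a framed link in an arbitrary rational homology sphere $M$. From a surgery presentation of $M$ we build, by a conifold transition, a symplectic Calabi--Yau threefold $\cX$ with a Lagrangian $\cL_K$. We prove that in every genus the open-closed Gromov--Witten potentials of $(\cX,\cL_K)$ converge and continue analytically along an explicit rational map. After explicit terms are removed, their restrictions to a linear subspace of the K\"ahler parameters are the large $N$ free energies of $U(N)$ Chern--Simons theory on $(M,K)$ at the trivial connection. Thus Gopakumar--Ooguri--Vafa duality extends to all rational homology spheres, including the hyperbolic ones.
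\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Historical background and motivation}
Consider $U(N)$ Chern--Simons theory on a rational homology sphere $M$, with coupling $\hbar$. The contribution of the trivial flat connection has a rigorous definition: it is the $\mathfrak{gl}_N$ evaluation $Z^M$ of the LMO invariant \cite{LMO,BGRT}, normalized by $Z^{S^3}=1$. In terms of $t=N\hbar$ it has a genus expansion
\[
\log Z^M=\sum_{g\ge0}\hbar^{2g-2}F^M_g(t).
\]
The basic problem of large $N$ duality is to find a Calabi--Yau threefold whose closed Gromov--Witten theory produces these functions, together with Lagrangians whose open Gromov--Witten theory produces the invariants of links in $M$.

For $S^3$ the answer is the resolved conifold \cite{GV}. Its potentials $C_g$ are given by
\begin{equation}\label{eq:conifold}
\log\cM(t)=-\sum_{d\ge1}\frac{e^{-dt}}{d\,(2\sinh(d\hbar/2))^2}=\sum_{g\ge0}\hbar^{2g-2}C_g(t),
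\end{equation}
and they agree with the unnormalized free energies of $S^3$ up to polynomial terms. The unnormalized free energies of $M$ are accordingly $C_g+F_g^M$. The extension to links in $S^3$ was predicted by Ooguri--Vafa \cite{OV} and proved by Ekholm--Shende \cite{ES1,ES2,ES3}.

Beyond $S^3$, work has centered on spherical manifolds $S^3/\Gamma$, where the candidate dual is the quotient of the resolved conifold by $\Gamma$. For cyclic $\Gamma\subset SU(2)$ this was proposed in \cite{AKMV}. Two new features appear there: the dual has several K\"ahler parameters, and the Chern--Simons expansion is reached only after analytic continuation away from large radius. Borot--Brini \cite{BB} conjectured for all finite $\Gamma\subset SU(2)$ that the LMO free energy is a restriction of the Gromov--Witten potential. Yu--Zong \cite{YZ} proved the mirror symmetry part of this picture for torus knots in $L(p,-1)$, and listed the large $N$ duality and the non-abelian case as open problems. For recent progress on mirror symmetry in type $D$, see \cite{FLM}.

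The quotient construction meets obstacles already for general lens spaces \cite{BGST}, and it gives no candidate when $\pi_1(M)$ is infinite. To our knowledge, no closed string dual has been established for a rational homology sphere with infinite fundamental group. In this paper we replace the quotient by Dehn surgery, and obtain a dual for every rational homology sphere and every link in it.

\subsection{Statement of the main result}
Present $M$ by surgery on a framed oriented link $L=L_1\cup\dots\cup L_\ell\subset S^3$. Its linking matrix $\La$ is invertible, and we write $\sigma$ for the signature. Let $K=K_1\cup\dots\cup K_r$ be a framed oriented link in $M$, possibly empty, which we place in $S^3\setminus L$.

In Section \ref{sec:geometry} we construct a non-compact symplectic $6$-manifold $\cX$ with $c_1=0$ and $b_2=2\ell+1$, and a union $\cL_K\subset\cX$ of $r$ Lagrangian solid tori. The manifold contains $\ell+1$ disjoint $(-1,-1)$-curves, with K\"ahler parameters
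\[
t_0=t,\qquad t_i=t+s_i\quad(1\le i\le\ell).
\]
The remaining Novikov variables are $Q_1,\dots,Q_\ell$.

Both theories give a family of partition functions $Z_\nu$, indexed by tuples $\nu=(\nu^1,\dots,\nu^r)$ of partitions. Let $\mathbf s_\nu$ be the product of the Schur functions of the $\nu^j$, written in power sums $p^j_d$. A \emph{winding list} is a sequence $\mu=((j_1,d_1),\dots,(j_n,d_n))$ of link components and positive integers. Put $p_\mu=\prod_k p^{j_k}_{d_k}/d_k$. The \emph{free energies} of the family are defined by
\begin{equation}\label{eq:free}
\log\sum_\nu Z_\nu\,\mathbf s_\nu=\sum_{g\ge0}\sum_{\mu}\frac{\hbar^{2g-2+n}}{n!}\,F_{g,\mu}\,p_\mu .
\end{equation}
We omit $\mu$ when it is empty. This defines the Gromov--Witten potentials $F^\cX_{g,\mu}(Q,s,t)$ (Section \ref{sec:A}) and the Chern--Simons free energies $F^M_{g,\mu}(t)$ (Section \ref{sec:CS}).

The analytic continuation takes place along the map
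\begin{equation}\label{eq:map}
Q_i=\frac{1-z_i}{1-b_iz_i}\prod_{j=1}^\ell z_j^{\La_{ij}},\qquad e^{-s_i}=b_i .
\end{equation}
Its Jacobian $-\partial\log Q/\partial\log z$ is
\begin{equation}\label{eq:A}
A=\operatorname{diag}\Big(\frac{z_i(1-b_i)}{(1-z_i)(1-b_iz_i)}\Big)-\La .
\end{equation}
So $(z,b)\mapsto(Q,b)$ is a local isomorphism on the connected variety
\[
\cB=\{(z,b)\in(\bC^*)^{2\ell}: z_i\ne1,\ b_iz_i\ne1,\ \det A\ne0\}.
\]
The \emph{large radius branch} is the solution of \eqref{eq:map} with $z\to(1,\dots,1)$ as $Q\to0$. For the open sector, put
\[
y_j=\prod_i(z_ie^{t/2})^{-\lk(L_i,K_j)},\qquad y^\mu=\prod_ky_{j_k}^{d_k}.
\]

\begin{theorem}\label{thm:main}
For every $g\ge0$ and every winding list $\mu$ on $K$, the following hold.
\begin{enumerate}
\item The series $F^\cX_{g,\mu}$ converges when all $t_a$ have positive real part and $Q$ is sufficiently small.
\item There is a function $G_{g,\mu}(z,b,t)$, holomorphic on a neighborhood of $\cB\times\{0\}$, whose Taylor coefficients in $t$ are rational in $(z,b)$, such that
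\begin{align*}
F^\cX_g&=C_g(t)+\sum_{i=1}^\ell C_g(s_i)+E_g+G_g,\\
F^\cX_{g,\mu}&=y^\mu\,G_{g,\mu}\qquad(\mu\ne\emptyset)
\end{align*}
on the large radius branch, for $s_i>0$ and small $Q$ and $t>0$. Here $E_0,E_1$ are the explicit functions \eqref{eq:E}, and $E_g=0$ for $g\ge2$.
\item For $b=(1,\dots,1)$ and every $z\in(\bC\setminus\{0,1\})^\ell$ we have
\[
G_{g,\mu}(z,b,t)=F^M_{g,\mu}(t).
\]
\end{enumerate}
In particular, after analytic continuation to the diagonal $t_0=t_1=\dots=t_\ell$,
\begin{equation}\label{eq:duality}
\Big(F^\cX_g-\sum_iC_g(s_i)\Big)\Big|_{s=0}=C_g(t)+F^M_g(t),\qquad
F^\cX_{g,\mu}\big|_{s=0}=y^\mu F^M_{g,\mu}(t)\quad(\mu\neq\emptyset).
\end{equation}
The first equality is exact for $g\ge2$. It holds up to a cubic polynomial in $t,\log Q_i$ for $g=0$, and up to a multiple of $t$ for $g=1$.
\end{theorem}

For instance, surgery with integer coefficient $p\ge5$ on the figure-eight knot is hyperbolic, and its dual has three K\"ahler parameters. The theorem also recovers the convergence of each $F^M_g$ near $t=0$, which is due to Garoufalidis--L\^e--Mari\~no \cite{GLM}.

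The theorem concerns the trivial flat connection. The manifold $\cX$ depends on $L$, and we do not claim that it is algebraic. For spherical $M$ it differs from the orbifold of \cite{BB,YZ}, so we make no statement about that orbifold. The curve counting foundations are those of Ekholm--Shende. We quote them as Theorem \ref{thm:ES} and use them only to prove Theorem \ref{thm:GW}.

Several ideas come from earlier work. Transitions along several spheres joined by annuli were used for toric threefolds in \cite{AMV,DFG}. Borhade--Ramadevi--Sarkar \cite{BRS} observed in examples that surgery sums over Young diagrams resemble closed string partition functions. The plumbings we start from are those of \cite{SW,AL}, and the stretching argument in Section \ref{sec:count} is that of \cite{ES1}. For $N=1$, Proposition \ref{prop:saddle} compares a Nahm-type sum with a formal Gaussian integral, as in \cite{GSWZ}.

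\subsection{Future work}
\subsubsection{Other flat connections}
We continue the potentials only for small $t$. It is natural to ask which other flat connections appear on the sheets that are reached at finite $t$.

\subsubsection{Dependence on the presentation}
One would like a geometric description of the effect of Kirby moves on $\cX$, and a comparison with the orbifolds of \cite{BB,YZ} in the spherical case.

\subsection{Overview of the paper}
Section \ref{sec:geometry} constructs $(\cX,\cL_K)$. Section \ref{sec:A} expresses its curve counts through colored HOMFLYPT invariants and proves convergence. Section \ref{sec:CS} writes the Chern--Simons invariants as formal matrix integrals. Section \ref{sec:duality} identifies the curve counts with a family of formal matrix integrals over $\cB$, which becomes the Chern--Simons integral at $b=1$.

\section{Framed links and conifold transition}\label{sec:geometry}

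\subsection{Plumbing along the surgery link}
Our local model is $T^*S^1\times\bC^2$, with angle $\theta$ on $S^1$. It is the cotangent bundle of each of the Lagrangians $S^1\times\bR^2$ and $S^1\times\sqrt{-1}\,\bR^2$. These meet cleanly along a circle, which has a product framing in each.

Let $S_0$ be the sphere containing $L\cup K$. For $1\le i\le\ell$, let $S_i$ be a $3$-sphere containing a zero-framed unknot. Use the framings to identify a tube around $L_i\subset S_0$ with the first model Lagrangian, and a tube around the unknot in $S_i$ with the second. Glue thin disk cotangent bundles of the spheres by these identifications and round the corners. The result is a Liouville domain $(Y,\omega)$, the plumbing of \cite[Section 2]{SW}. The conormal bundle $\cL_j\subset Y$ of $K_j$ is a solid torus, conical near $\partial Y$, which meets $S_0$ in the same local model.

\begin{remark}
Lagrangian surgery on the spheres along the $\ell$ circles glues an unknot complement to each boundary torus of the exterior of $L$, so that the framing curve bounds a disk. Thus $M$ itself is a Lagrangian submanifold of $Y$; compare \cite{SW,AL}. This motivates the construction but is not used in the proofs.
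\end{remark}

Next we make the Lagrangians disjoint. On $S_i$, $i\ge1$, choose a $1$-form $\eta$ equal to $d\theta$ on the gluing region. On $\cL_j$, choose $\eta$ equal to $d\theta$ near the core and to $0$ near the boundary. Replace each of these Lagrangians by the graph of $\ep\eta$ in its Weinstein neighborhood, with projection $\pi$. The form $\omega$ restricts to $\ep\,d\eta$ on the graph. So we subtract from $\omega$ the closed forms
\[
\ep\,\pi^*d\eta\quad\text{for }S_i,\qquad \ep\,d\big(\psi\,\pi^*(\eta-d\theta)\big)\quad\text{for }\cL_j,
\]
where $\psi$ is a cutoff equal to $1$ near $\cL_j$. These forms vanish near $S_0$ and extend by zero to $Y$. For small $\ep>0$ we obtain a symplectic form $\omega_\ep$ and an embedded Lagrangian
\[
\bfL=S_0\sqcup\dots\sqcup S_\ell\sqcup\cL_K,\qquad \cL_K=\textstyle\bigsqcup_j\cL_j .
\]
Each component of $L\cup K$ has become an annulus $S^1\times[0,\ep]\times\{0\}$ in its local model, of area $2\pi\ep$, with one boundary on $S_0$ and the other on $S_i$ or $\cL_j$.

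\begin{lemma}\label{lem:top}
We have $c_1(Y)=0$, and $\bfL$ has Maslov class zero. The annuli form a basis of $H_2(Y,\bfL)\cong H_2(Y,\cL_K)$. Each component of $\bfL$ bounds, modulo $\partial Y$, a $4$-chain disjoint from the other components.
\end{lemma}

\begin{proof}
The complexified volume form of each sphere trivializes $\det TY$ over its cotangent bundle. In a gluing region two such trivializations differ by a constant, so after rescaling they glue. The spheres and the conormals have constant phase up to homotopy. This proves the first claim.

The domain $Y$ retracts onto the union of the spheres glued along circles. By Mayer--Vietoris, $H_1(Y)=0$, the group $H_2(Y)$ is free on the capped-off annuli of the $L_i$, and $H_3(Y)$ is free on the spheres. The exact sequence of the pair gives the second claim.

Let $\bfL'$ be the union of all components but one. The obstruction to the last claim lies in $H^3(Y,\bfL')$. Since $H^2(\bfL')=0$, this group injects into $H^3(Y)=\operatorname{Hom}(H_3(Y),\bZ)$. The obstruction maps to the intersection numbers with the spheres. These vanish because the components are disjoint and $\chi(S^3)=0$.
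\end{proof}

\subsection{The conifold transition}\label{sec:transition}
We apply the construction of \cite{STY}. Let $Y^\circ=Y\setminus\bigcup_{a=0}^\ell S_a$. A punctured neighborhood of $S_a$ is symplectomorphic to a punctured neighborhood of the vertex of the quadric cone in $\bC^4$. Fill in each vertex by a small resolution, a subvariety of $\bC^4\times\bP^1$ with exceptional curve $\Gamma_a$. Call the result $\cX$.

The curves $\Gamma_a$ have real codimension four, so $c_1(\cX)=0$ and $H_2(\cX,\cL_K)=H_2(Y^\circ,\cL_K)$. The class of $\Gamma_a$ is that of a small $2$-sphere linking $S_a$, and the two small resolutions give its two orientations. By Lemma \ref{lem:top} there is an exact sequence
\begin{equation}\label{eq:H2}
0\to\bigoplus_{a=0}^\ell\bZ\,\Gamma_a\to H_2(\cX,\cL_K)\to H_2(Y,\bfL)\to0 .
\end{equation}
Since the $\Gamma_a$ are independent and $H^2(\cL_K)=0$, there is a closed $2$-form $\varpi$ on $\cX$ which equals the pullback of the Fubini--Study form near each $\Gamma_a$ and vanishes near $\cL_K$. For $0<\delta\ll\ep$, the form $\omega_\ep+\delta\varpi$ is symplectic on $\cX$, and $\cL_K$ is a Lagrangian of Maslov class zero.

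Near the boundary of $Y$ or $\cX$ we use compatible almost complex structures that are $C^1$-close to a fixed one of contact type, and equal to it near $\cL_K$. They exist because the changes to $\omega$ are small and vanish near $\partial\cL_K$. The radial function is then strictly plurisubharmonic, and on a holomorphic curve it satisfies the Neumann condition along $\cL_K$. By the maximum principle, non-constant compact holomorphic curves avoid a fixed collar. From now on we discard the boundary.

\section{Open-closed Gromov--Witten theory: the A-model}\label{sec:A}

\subsection{Skein-valued Gromov--Witten invariants}
Put $q=e^\hbar$. We use the framed HOMFLYPT skein in which the difference of the two crossings is $q^{1/2}-q^{-1/2}$ times the smoothing, a positive curl is the \emph{framing variable} $e^{t/2}$, and the unknot is $\sinh(t/2)/\sinh(\hbar/2)$. The positive skein of the solid torus is the ring of symmetric functions. We write $W_\la$ for the Schur elements and $\mathsf P_d$ for the power sums.

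Cabling $L\cup K$ by the $W_{\la^i}$ and $W_{\nu^j}$ gives the colored invariant $H_{\la,\nu}(t)$. At $t=N\hbar$ it is the quantum $\mathfrak{gl}_N$ invariant, and it vanishes if a partition has more than $N$ rows. For the unknot one gets
\begin{equation}\label{eq:hook}
\dim_t\la=\prod_{\square\in\la}\frac{\sinh\big((t+\hbar c(\square))/2\big)}{\sinh\big(\hbar h(\square)/2\big)},
\end{equation}
where $c$ is the content and $h$ the hook length.

\begin{theorem}[Ekholm--Shende]\label{thm:ES}
Consider a symplectic Calabi--Yau threefold and an oriented spin Lagrangian of Maslov class zero, with bounding $4$-chains as in \cite[Section 2]{ES1}, such that Gromov compactness holds.
\begin{enumerate}
\item[(a)] {\rm(\cite{ES1}, \cite[Theorem 1.1]{ES2})} In each relative homology class there is a deformation invariant count of possibly disconnected perturbed holomorphic curves without components of area zero. A curve $u$ is weighted by $(q^{1/2}-q^{-1/2})^{-\chi(u)}$, by the class of $\partial u$ in the skein of the Lagrangian, and by the framing variable of each component raised to the linking number of $u$ with twice that component. The perturbations are local: curves with disjoint images can be perturbed independently.
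\item[(b)] {\rm(\cite[Theorem 1.4]{ES2})} If the Lagrangian is empty, this count is the disconnected Gromov--Witten partition function, without constant maps.
\item[(c)] {\rm(\cite[Theorem 1.1]{ES3})} Suppose that an annulus has the local model of Section \ref{sec:geometry}, with its standard complex structure, and that only covers of the annulus enter this neighborhood. If the two Lagrangians are suitably oriented, these covers contribute $\sum_\la\gamma^{|\la|}W_\la\otimes W_\la$, where $\gamma$ is a signed monomial in the framing variables.
\end{enumerate}
\end{theorem}

The sign convention in (b) amounts to putting $\hbar=\sqrt{-1}\,g_s$ in the usual generating series. A $(-1,-1)$-curve with K\"ahler parameter $t$ then contributes $\cM(t)$, by \cite{FP}.

We keep the given orientation of $S_0$ and orient the other components of $\bfL$ as in (c). This is possible because a reflection of $\bR^2$ reverses both orientations in the model. Lemma \ref{lem:top} supplies the $4$-chains. Linking with $2S_a$ is a homomorphism $e_a:H_2(\cX,\cL_K)\to\bZ$, and we choose the small resolutions so that $e_a(\Gamma_{a'})=-2\delta_{aa'}$. Let $d_i(\beta)$ be the multiplicity of the annulus of $L_i$ in the image of $\beta$ under \eqref{eq:H2}. We give the class $\beta$ the weight
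\begin{equation}\label{eq:weight}
\varsigma(\beta)\prod_{i=1}^\ell Q_i^{d_i(\beta)}\prod_{a=0}^\ell e^{t_ae_a(\beta)/2},
\end{equation}
where $\varsigma$ is a sign character of $H_2(Y,\bfL)$. We are free to choose $\varsigma$, and to add to $e_a$ any homomorphism $H_2(Y,\bfL)\to\bZ$. This is a choice of flat coordinates.

Let $Z^\cX_\nu$ be the coefficient of $\bigotimes_jW_{\nu^j}$ in the weighted count of $(\cX,\cL_K)$, with the framing variables of $\cL_K$ set to $1$. When $K$ is empty, (b) says that $Z^\cX_\emptyset$ is the ordinary closed Gromov--Witten partition function of $\cX$.

\subsection{The partition function}\label{sec:count}
Put $\La_i=\sum_j\La_{ij}$ and $\bar\La=\sum_i\La_i$.

\begin{theorem}\label{thm:GW}
For a suitable choice of the coordinates in \eqref{eq:weight}, we have $Z^\cX_\nu=Z'_\nu\prod_{a=0}^\ell\cM(t_a)$, where
\begin{equation}\label{eq:Zprime}
Z'_\nu=\sum_{\la^1,\dots,\la^\ell}H_{\la,\nu}(t)\prod_{i=1}^\ell\big(Q_ie^{(t\La_i-s_i)/2}\big)^{|\la^i|}\dim_{t+s_i}\la^i .
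\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: the count in $Y$.} Consider the classes in $H_2(Y,\bfL)$ of area at most $2\pi\ep d$, with $d$ fixed. By deformation invariance we may take $\ep$ as small as we wish. Choose $J$ standard on the local models and close to a structure independent of $\ep$. Outside the local models, a ball of fixed small radius meets at most one component of $\bfL$. By monotonicity, a non-constant curve through its center has area bounded below independently of $\ep$. So for small $\ep$ all our curves lie in the local models.

The projection of such a curve to $\bC^2$ has boundary on $\bR^2\cup\sqrt{-1}\,\bR^2$. It has area zero by Stokes' theorem, and is therefore locally constant. If the constant is not $0$, the projection to $T^*S^1$ has boundary on at most one circle and is constant too. Hence the curves are covers of the annuli.

The count is defined one class at a time, so Theorem \ref{thm:ES}(c) applies. In the skein of $S_0$ the boundaries evaluate to $H_{\la,\nu}(t_0)$, and in the skein of $S_i$ they evaluate to $\dim_{t_i}\la^i$. The count of $(Y,\bfL)$ is thus \eqref{eq:Zprime}, up to a signed monomial for each annulus. The choice of coordinates absorbs these monomials.

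\emph{Step 2: the count in $Y^\circ$.} Choose a generic path $J_\tau$, $0\le\tau\le\delta$, on $Y^\circ$, compatible with $\omega_\ep+\tau\varpi$ and equal to the complex structure of the cone near the deleted spheres. These ends are negative cylindrical ends, whose Reeb flow is the scalar circle action.

We claim that there is no finite energy $J_\tau$-curve with a puncture. Compactify the ends by blowing up the vertices, with exceptional divisor $\mathsf D$. The first Chern class of the blowup is dual to $-\mathsf D$. A punctured curve extends to a compact curve which meets $\mathsf D$ and is not contained in it. Passing to the underlying simple curve, or to a simple piece in the bordered case \cite{Laz}, we get a simple curve $u$ with the same properties. It leaves the neighborhood of $\mathsf D$, so it passes through the region where $J_\tau$ is generic. Its index is $-2\,u\cdot\mathsf D\le-2$, so it does not occur in a generic path. This proves the claim.

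By SFT compactness \cite{BEHWZ}, the compact $J_\tau$-curves of fixed class and bounded topology therefore stay in a compact subset of $Y^\circ$. Their count $Z^\circ$, with weights \eqref{eq:weight}, is defined and independent of $\tau$.

\emph{Step 3: stretching.} Stretch $Y$ around the spheres, with $J_0$ on the outside. A non-constant component of a limit building in a neck or in $T^*S^3$ has a positive puncture, by exactness. This would force a puncture in the top level, contrary to Step 2. So for fixed class, bounded topology and a long neck, the curves in $(Y,\bfL)$ are exactly the compact curves in $(Y^\circ,\cL_K)$. We use the same perturbations for both. Since the linking weights are those of \eqref{eq:weight}, the count of $(Y,\bfL)$ is $Z^\circ$.

Now stretch $\cX$ around the $\Gamma_a$, with $J_\delta$ outside and the standard structure inside. By Step 2 again, a connected limit building lies entirely in $Y^\circ$ or entirely in a resolved conifold. In the second case it covers $\Gamma_a$. By locality and Theorem \ref{thm:ES}(b), the count of $(\cX,\cL_K)$ is $Z^\circ\prod_a\cM(t_a)$.
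\end{proof}

\subsection{Convergence}
Apply \eqref{eq:free} to the family $H_{\la,\nu}$, with winding lists on all components of $L\cup K$. Denote the resulting free energies by $h_{g,\mu}(t)$.

\begin{lemma}\label{lem:bound}
This family has an expansion of the form \eqref{eq:free}. For each $g$ and $T$ there is a constant $C$ such that $|h_{g,\mu}(t)|\le n!\,C^d$ for all $|t|\le T$ and all winding lists $\mu$ of length $n$ and total winding $d=\sum_kd_k$.
\end{lemma}

\begin{proof}
Constants below depend only on the link, $g$ and $T$. The coefficient of $p_\mu/n!$ in the logarithm is the joint cumulant of the $n$ insertions $\mathsf P_{d_k}$. By \cite{MM}, $\mathsf P_e$ is $\sinh(\hbar/2)/\sinh(e\hbar/2)$ times the sum of the closures of the braids $\sigma_1\cdots\sigma_i\sigma_{i+1}^{-1}\cdots\sigma_{e-1}^{-1}$, $0\le i<e$. Write $L\cup K$ as a closed braid with blackboard framing and insert these patterns. At the cost of a factor $C^d$, it suffices to treat one of the resulting closed braids. It has $n$ components and $D\le Cd$ strands. Its cumulant is $\hbar^n$ times an even function of $\hbar$, by the skein relation.

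Take $t=N\hbar$ and use the state sum of \cite{Tu}, with colors $0,\dots,N-1$. A closing strand of color $i$ has weight $q^{i-(N-1)/2}$. A crossing of sign $\pm$ acts by the flip plus a diagonal operator $r_\pm$. The nonzero entries of $r_\pm$ are
\[
r_\pm(i,i)=q^{\pm1/2}-1,\qquad r_\pm(i,j)=\pm(q^{1/2}-q^{-1/2})\quad\text{if }\pm(j-i)>0 .
\]
Expand according to the set $B$ of crossings at which $r_\pm$ is chosen. This set defines a ribbon graph. Its vertices are the $n$ components, its edges are the $k=|B|$ crossings, and its faces are the $f$ circles obtained by smoothing these crossings. The weight of $B$ is a sum over colorings of the faces, and it is multiplicative over connected components of the graph. So the cumulant is the sum over the connected $B$. If such a graph has genus $g'$, then $k-f=2g'-2+n$. Each face is a closed braid, so $f\le D$.

Group the colorings by the weak order they induce on the faces. There are at most $c!\,f^{2(f-c)}$ weak orders with $c$ classes. Fix one, let $w_1,\dots,w_c\ge1$ be the numbers of closing strands in its classes, and put $v_\alpha=w_{\alpha+1}+\dots+w_c$. Summing geometric series gives
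\[
\sum_{0\le i_1<\dots<i_c<N}q^{\sum w_\alpha i_\alpha}
=q^{v_1+\dots+v_c}\sum_{\alpha=0}^c\frac{e^{tv_\alpha}}{\prod_{\beta\ne\alpha}(q^{v_\alpha}-q^{v_\beta})}.
\]
In this form the state sum is a Laurent polynomial in $e^{t/2}$, so it is valid for all $t$. The $v_\alpha$ are strictly decreasing integers in $[0,D]$. For $|\hbar|\le1/D$, the $\alpha$-th denominator therefore has modulus at least $(|\hbar|/C)^c\,\alpha!\,(c-\alpha)!$. Hence the weak order contributes $\hbar^{k-c}$ times a function that is holomorphic and bounded by $C^{d+k}/c!$ on this disk.

Now $k-c=2g'-2+n+(f-c)\ge n-2$, which proves the first assertion. Only terms with $g'\le g$ and $f-c\le2g$ contribute to $h_{g,\mu}$, and they have $k\le Cd$. By Cauchy's estimate, each $B$ contributes at most $C^d$.

It remains to count the sets $B$. The cabled diagram can be cut into at most $Cd$ embedded arcs, any two of which cross at most once. Then $B$ is determined by the number of half-edges on each arc and by the matching of the half-edges. There are at most $C^d$ choices for the numbers. The matching is determined by a rooted map of genus at most $g$ with $k$ edges, a numbering of its vertices, and a first half-edge at each vertex. There are at most $C^k$ such maps \cite{BC}, $n!$ numberings, and $4^k$ choices of first half-edges. The bound follows.
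\end{proof}

\begin{coro}\label{cor:conv}
For $t$ and $s$ in any bounded set, the free energy $F'_{g,\mu}$ of the family $Z'_\nu$ converges uniformly for small $Q$.
\end{coro}

\begin{proof}
The series $\sum_\nu Z'_\nu\mathbf s_\nu$ is obtained from $\sum H_{\la,\nu}\mathbf s_\la\mathbf s_\nu$ by substituting
\[
p^i_e=\big(Q_ie^{(t\La_i-s_i)/2}\big)^e\,\frac{\sinh(e(t+s_i)/2)}{\sinh(e\hbar/2)}
\]
on the components $L_i$. Consider a winding list on $L$ of length $m$ and total winding $d$. By Cauchy's estimate on $|\hbar|=1/d$, the Taylor coefficients of $\prod_k\hbar\,p^{i_k}_{d_k}$ up to order $2g$ are at most $(C\max|Q_i|)^d$. There are at most $(2\ell)^d$ such lists, and $(m+n)!/m!\le(d+n)^n$, where $n$ is the length of $\mu$. Now apply Lemma \ref{lem:bound}.
\end{proof}

\section{Matrix integrals and perturbative Chern--Simons theory}\label{sec:CS}

In this section $N$ is fixed and $t=N\hbar$. Let $\rho=(\frac{N+1}2-j)_{j=1}^N$, so that $|\rho|^2=(N^3-N)/12$, and put
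\[
\Delta(x)=\prod_{j<k}(x_j-x_k),\qquad \widetilde\Delta(x)=\prod_{j<k}2\sinh\frac{x_j-x_k}2,\qquad \Omega=\frac{\widetilde\Delta(\hbar\rho)}{\Delta(\hbar\rho)} .
\]
We write $\dim\la$ for the dimension of the $\mathfrak{gl}_N$-module of highest weight $\la$.

\subsection{The Kontsevich integral as a function of matrices}
Let $X=(X_1,\dots,X_\ell)$ be Hermitian $N\times N$ matrices, and put $\La(X)=\frac12\sum\La_{ij}\tr X_iX_j$. Write $\Av_xf$ for the average of $f(X)$ over independent unitary conjugations, where $X_i$ has spectrum $x^i$. A term $\hbar^ef(X)$, with $f$ homogeneous of degree $m$, is said to have \emph{type} $(e,m)$ and \emph{weight} $e+m/2$. Put $k_i(\nu)=\sum_j\lk(L_i,K_j)|\nu^j|$.

\begin{prop}\label{prop:Kont}
There are formal series $P(X;\hbar)$ and $R_\nu(X;\hbar)$ with the following properties.
\begin{enumerate}
\item If all $\la^i$ have at most $N$ rows, then
\[
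H_{\la,\nu}(t)\prod_i\dim_t\la^i=\prod_i(\dim\la^i)^2\cdot\Av_{\hbar(\la+\rho)}\big(e^{\La(X)/\hbar+P}R_\nu\big).
\]
\item All terms of $P$ have $e\ge-1$ and positive weight. The series $R_\nu$ is a power series in $X$ and $\hbar$. It vanishes if some $\nu^j$ has more than $N$ rows, and otherwise has constant term $\prod_j\dim\nu^j$.
\item For scalars $x_1,\dots,x_\ell$ we have $P(X+x)=P(X)$ and $R_\nu(X+x)=e^{\sum k_i(\nu)x_i}R_\nu(X)$.
\end{enumerate}
\end{prop}

\begin{proof}
Take the Kontsevich integral of $L\cup K$, and multiply it on each $L_i$ by the Kontsevich integral of the unknot. Represent the result by a group-like series of Jacobi diagrams on intervals. On each $L_i$ apply the inverse of the wheeling isomorphism \cite{BLT}, so that the legs on $L_i$ become unordered. We obtain the exponential of a series of connected diagrams, whose part without trivalent vertices is given by the linking numbers \cite{BGRT,BL}. Connected diagrams with no leg on $K$ are central, so their exponential factors out.

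Apply the weight system of $\mathfrak{gl}_N$ with the trace form, with a factor $\hbar$ for each unit of degree. Insert $X_i/\hbar$ in the legs on $L_i$, and take the trace in the representation $\nu^j$ on $K_j$. The first factor becomes $e^{\La(X)/\hbar+P}$, where $P$ collects the diagrams with a trivalent vertex. The second factor defines $R_\nu$.

The weight system takes the Kontsevich integral to the quantum invariant \cite{LM}, and takes wheeling to the Duflo map. The Duflo image of an invariant polynomial $f$ acts in the representation $\la$ by $f(\la+\rho)$. By equivariance, the Duflo image of any polynomial $f$ has trace $\dim\la\cdot\Av_{\la+\rho}f$. The extra unknot factor acts by $\dim_t\la/\dim\la$. This proves (1).

A connected diagram of degree $D$ has at most $D+1$ legs, with equality only for trees. If $m$ of its legs are on $L$, it has type $(D-m,m)$. A tree with a trivalent vertex has at least three legs. This gives (2).

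Differentiation in the direction $X_i=\mathbf 1$ kills every leg attached to a trivalent vertex, because $\mathbf 1$ is central. It turns the chord from $L_i$ to $K_j$ into $\mathbf 1\in\mathfrak{gl}_N$, which acts by $|\nu^j|$. This proves (3).
\end{proof}

\subsection{The LMO invariant}
For an invertible symmetric $\ell\times\ell$ matrix $A$, let $\langle\,\cdot\,\rangle_A$ be the expectation given by Wick's rule for the weight $\exp(-\frac1{2\hbar}\sum A_{ij}\tr X_iX_j)$. It sends a term of weight $w$ to a multiple of $\hbar^w$.

We use the LMO invariant in its \AA rhus form \cite{BGRT,BL}. For the pair $(M,K)$, its $\mathfrak{gl}_N$ evaluation is $\langle e^PR_\nu\rangle_{-\La}$, divided by the value of the same expression on the $(\pm1)$-framed unknot once for each eigenvalue of $\La$ of sign $\pm$. Wheeling does not affect these integrals, since it differs from symmetrization by total derivatives \cite{BL}.

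For the $(\pm1)$-framed unknot, Proposition \ref{prop:Kont}(1) gives $e^P=\Omega^{-2}e^{\mp\hbar|\rho|^2/2}(\widetilde\Delta/\Delta)^2$ as a function of the eigenvalues. For independent Gaussian variables of variance $v$, the Weyl denominator formula gives
\begin{equation}\label{eq:Mehta}
\mathbb E\,\widetilde\Delta^2=N!\,e^{v|\rho|^2}\widetilde\Delta(v\rho),\qquad \mathbb E\,\Delta^2=N!\,\Delta(v\rho).
\end{equation}
Taking $v=\mp\hbar$, we find the value $\Omega^{-1}e^{\mp3\hbar|\rho|^2/2}$. The Chern--Simons partition functions are therefore
\begin{equation}\label{eq:LMO}
Z^M_\nu=\Omega^\ell\,e^{3\sigma\hbar|\rho|^2/2}\,\big\langle e^PR_\nu\big\rangle_{-\La}.
\end{equation}
The power series $F^M_{g,\mu}(t)$ are defined by requiring \eqref{eq:free} to hold for this family at $t=N\hbar$ for every $N$.

\section{All genus open-closed large $N$ duality}\label{sec:duality}

In the first two subsections we fix $N$ and real numbers $s_i>0$, and put $t=N\hbar$ and $b_i=e^{-s_i}$.

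\subsection{The curve count as a discrete matrix integral}
Put
\[
\varphi(x)=\prod_{k\ge0}\big(1-e^{-x-(k+1/2)\hbar}\big),\qquad w_i(x)=Q_i^{x/\hbar}\,\frac{\varphi(x)}{\varphi(x+s_i)},
\]
so that
\begin{equation}\label{eq:ratio}
\frac{w_i(x+\hbar)}{w_i(x)}=Q_i\,\frac{1-b_ie^{-x-\hbar/2}}{1-e^{-x-\hbar/2}} .
\end{equation}
Let $x(\la)=\hbar(\la+\rho)+t/2$, viewed as a diagonal matrix. Its entries are $\hbar(\la_j+N-j+\frac12)$. Define
\[
\Phi(f)=\sum_{\la^1,\dots,\la^\ell}\ \prod_i\Big((\dim\la^i)^2\,\frac{\det w_i(x(\la^i))}{\det w_i(x(\emptyset))}\Big)\Av_{x(\la)}f ,
\]
where the partitions have at most $N$ rows. By \eqref{eq:ratio} we may regard $\Phi(f)$ as an element of $\bC((\hbar))[[Q]]$.

By \eqref{eq:hook} and \eqref{eq:ratio}, the ratio of determinants is $(Q_ie^{-s_i/2})^{|\la^i|}\dim_{t+s_i}\la^i/\dim_t\la^i$. If $X$ has spectrum $x(\la)$, then $\tr X_i=\hbar|\la^i|+Nt/2$, and so
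\[
\frac{\La(X-t/2)}\hbar=\frac{\La(X)}\hbar-\frac t2\sum_i\La_i|\la^i|-\frac{\bar\La t^3}{8\hbar^2}.
\]
Proposition \ref{prop:Kont} now turns \eqref{eq:Zprime} into
\begin{equation}\label{eq:discrete}
Z'_\nu=e^{-\bar\La t^3/8\hbar^2-t\sum k_i(\nu)/2}\ \Phi\big(e^{\La(X)/\hbar+P}R_\nu\big).
\end{equation}

We first study $\Phi$ on polynomials. Define $c_k$ by $1/(2\sinh(y/2))=\sum_{k\ge0}c_ky^{2k-1}$. For $x>0$ and $\hbar\to0^+$,
\begin{equation}\label{eq:logw}
\log w_i(x)\sim\frac{x\log Q_i}\hbar+\sum_{k\ge0}c_k\hbar^{2k-1}\big(\Li_{2-2k}(b_ie^{-x})-\Li_{2-2k}(e^{-x})\big),
\end{equation}
locally uniformly and with all derivatives. For $0<Q_i<1$ the leading term has a unique maximum $x_i^\circ$, which is nondegenerate. Normalize the Lebesgue measure $dX$ by $\int e^{-\sum\tr X_i^2/2\hbar}\,dX=1$, and put
\[
\Pi=\prod_{i=1}^\ell\Big(\Omega\,Q_i^{-N^2/2}\,\frac{\cM(s_i)}{\cM(s_i+t)}\,\exp\Big(\frac{\pi^2t}{6\hbar^2}-\frac{t^3}{12\hbar^2}+\frac t{24}\Big)\Big).
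\]

\begin{lemma}\label{lem:free}
Let $f$ be a polynomial in $X$, and put $\mathsf g=\sum_i(\Li_2(Q_i)-\Li_2(b_iQ_i))$.
\begin{enumerate}
\item The series $e^{-N\mathsf g/\hbar}\Phi(f)$ is a Laurent series in $\hbar$ whose coefficients converge for $|Q_i|<1$. For $0<Q_i<1$ it is the asymptotic expansion, as $\hbar\to0^+$, of the corresponding convergent sum.
\item For $0<Q_i<1$ we have, to all orders in $\hbar$,
\[
\Phi(f)\sim\Pi\int f(X)\prod_i\det w_i(X_i)\,dX,
\]
where the integral is over a small neighborhood of the scalar point $x^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Weyl's formula gives $\dim\la=\Delta(x(\la))/\Delta(\hbar\rho)$. The function $\prod_i\Delta(x^i)^2\Av_xf$ is a polynomial, symmetric in each $x^i$ and vanishing on the diagonals. Hence
\begin{equation}\label{eq:lattice}
\Phi(f)=\frac{\sum_x\Av_xf\,\prod_i\Delta(x^i)^2\prod_{i,j}w_i(x^i_j)}{\prod_i\big(N!\,\Delta(\hbar\rho)^2\det w_i(x(\emptyset))\big)},
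\end{equation}
where all the $x^i_j$ range independently over $\hbar(\frac12+\bZ_{\ge0})$. The numerator is thus a polynomial in the one-variable sums $\sum_xx^kw_i(x)$, homogeneous of degree $N$ for each $i$.

By the $q$-binomial theorem,
\[
\sum_x\frac{w_i(x)}{w_i(\hbar/2)}=e^{\mathsf g_i/\hbar},\qquad \mathsf g_i=\sum_{d\ge1}\frac{Q_i^d}{d}\,\frac{\hbar\,(1-b_i^de^{-d\hbar})}{1-e^{-d\hbar}} .
\]
Powers of $x$ are inserted by the operator $\hbar(Q_i\partial_{Q_i}+\frac12)$. The function $\mathsf g_i$ is holomorphic in $|Q_i|<1$ and smooth in $\hbar\ge0$, and it may be differentiated term by term. Also $\sum_i\mathsf g_i=\mathsf g$ at $\hbar=0$. Finally, $w_i(\hbar/2)^N/\det w_i(x(\emptyset))$ is a power of $Q_i$ times a meromorphic function of $\hbar$. This proves (1).

The ratio \eqref{eq:ratio} is decreasing in $x$. So the terms of $\sum_xx^kw_i(x)$ outside a neighborhood of $x_i^\circ$ have exponentially small total relative to $w_i(x_i^\circ)$, and we may insert a smooth cutoff. The $m$-th derivative of the summand is then $O(\hbar^{-m/2})\,w_i(x_i^\circ)$, while the mesh is $\hbar$. By Poisson summation, the sum equals $\hbar^{-1}$ times the integral, up to $O(\hbar^\infty)\,w_i(x_i^\circ)$. Substitute this in \eqref{eq:lattice} and apply the Weyl integration formula, whose constant is fixed by \eqref{eq:Mehta}. We get (2) with the prefactor
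\[
\prod_i\frac{(2\pi/\hbar)^{N/2}}{\Delta(\hbar\rho)\det w_i(x(\emptyset))} .
\]
To identify it, use $\cM(s)=\prod_{k\ge1}(1-e^{-s-k\hbar})^k$ to write
\[
\det w_i(x(\emptyset))=Q_i^{N^2/2}\,\frac{\cM(s_i+t)}{\cM(s_i)}\cdot\frac{\varphi(\hbar/2)^N}{e^{-\hbar|\rho|^2}\widetilde\Delta(\hbar\rho)} .
\]
The modularity of Dedekind's function gives $\varphi(\hbar/2)\sim(2\pi/\hbar)^{1/2}e^{-\pi^2/6\hbar+\hbar/24}$ to all orders. So the prefactor is $\Pi$.
\end{proof}

\subsection{The saddle point formula}
We now include the factor $e^{\La(X)/\hbar+P}$. On scalar matrices, with $z_i=e^{-x_i}$, the leading part of the exponent is $NV/\hbar$, where
\begin{equation}\label{eq:V}
V=\frac12\sum_{i,j}\La_{ij}x_ix_j+\sum_i\big(x_i\log Q_i+\Li_2(b_iz_i)-\Li_2(z_i)\big).
\end{equation}
The critical point equation of $V$ is \eqref{eq:map}, and its Hessian is $-A$. By Proposition \ref{prop:Kont}, the coefficient of $\hbar^{-1}$ in $P$ vanishes to third order along the scalars. So a scalar critical point is a critical point of the whole matrix integral, and $P$ does not change the Hessian there.

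Shift the critical point to the origin. The terms of \eqref{eq:logw} that remain are
\begin{equation}\label{eq:U}
U=\sum_i\sum_{\substack{k,m\ge0\\k\ge1\text{ or }m\ge3}}c_k\hbar^{2k-1}\,\frac{\tr(-X_i)^m}{m!}\big(\Li_{2-2k-m}(b_iz_i)-\Li_{2-2k-m}(z_i)\big).
\end{equation}
All of them have positive weight. The polylogarithms in \eqref{eq:U} have nonpositive index, so they are rational functions. Put $y^\nu=\prod_jy_j^{|\nu^j|}$.

\begin{prop}\label{prop:saddle}
On the large radius branch,
\begin{equation}\label{eq:saddle}
Z'_\nu=e^{-\bar\La t^3/8\hbar^2}\;\Pi\;e^{NV/\hbar}(\det A)^{-N^2/2}\;y^\nu\,\big\langle e^{U+P}R_\nu\big\rangle_A .
\end{equation}
This means that either both sides vanish, or each coefficient in $\hbar$ of the logarithm of the right side is holomorphic at $Q=0$ and has the corresponding coefficient of $\log Z'_\nu$ as its Taylor series.
\end{prop}

\begin{proof}
The series $P$ is only formal, so we deduce the statement from Lemma \ref{lem:free} by turning on the interaction with a parameter. We may assume that every $\nu^j$ has at most $N$ rows. By Proposition \ref{prop:Kont} we can write $e^{\La(X)/\hbar+P}R_\nu=e^\cK\prod_j\dim\nu^j$, with
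\[
\cK=\La(X)/\hbar+\sum_ik_i(\nu)\tr X_i/N+\widetilde P .
\]
Here $\widetilde P$ is invariant under scalar translations, and its terms have $e\ge-1$ and positive weight.

Omit from $\widetilde P$ the terms of weight greater than $w$. This changes the logarithm of the right side of \eqref{eq:saddle} by $O(\hbar^w)$. Since $x(\la)=O(\hbar)$ for fixed $\la$, it changes the coefficient of $Q^d$ in $\log\Phi(e^\cK)$ by $O(\hbar^{w-|d|})$. As $w$ is arbitrary, we may assume that $\hbar\cK$ is a polynomial in $X$ and $\hbar$.

Put $I(\kappa)=\Phi(e^{\kappa\cK})$. Each coefficient of $\log I(\kappa)$ in $Q$ and $\hbar$ is a polynomial in $\kappa$. Let $x(\kappa,Q)$ be the small solution of
\[
Q_i=\frac{1-e^{-x_i}}{1-b_ie^{-x_i}}\,e^{-\kappa\sum_j\La_{ij}x_j}.
\]
There is $\delta_0>0$ such that it is holomorphic for $|\kappa|<2$ and $|Q_i|<\delta_0$, with $x_i=(1-b_i)Q_i(1+O(Q))$. Let $A_\kappa$ be \eqref{eq:A} with $\kappa\La$ in place of $\La$. Then
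\begin{equation}\label{eq:det}
\det A_\kappa\cdot\prod_i(1-b_i)Q_i=1+O(Q).
\end{equation}
Let $J(\kappa)$ be $\Pi$ times the formal saddle point expansion of $\int e^{\kappa\cK}\prod_i\det w_i(X_i)\,dX$ at $x(\kappa,Q)$. After shrinking $\delta_0$, each coefficient in $\hbar$ of $\log J(\kappa)$ is single-valued and holomorphic for $|\kappa|<2$ and $0<|Q_i|<\delta_0$. For the leading term this holds because $\Li_2(e^{-x})-x\log x$ is holomorphic at $0$. For the next term it follows from \eqref{eq:det}. The higher terms are rational in $z$ and $\kappa$, with poles only where $z_i=1$, $b_iz_i=1$ or $\det A_\kappa=0$.

Fix small $Q_i>0$. For small real $\kappa$, Laplace's method applies to the integral over a fixed neighborhood of $x^\circ$. It gives the expansion $J(\kappa)$, which may be differentiated in $\kappa$. By Lemma \ref{lem:free}, applied to the powers of $\cK$,
\[
\partial_\kappa^mJ(0)=\Phi(\cK^m)=\partial_\kappa^mI(0)\qquad(m\ge0).
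\]
After division by $e^{N\mathsf g/\hbar}$, these are identities of Laurent series in $\hbar$ with coefficients holomorphic at $Q=0$. For $m=0$ the series begins in order $\hbar^0$ with coefficient $1+O(Q)$, by \eqref{eq:det}, so it is invertible in this ring. Therefore $\log I$ and $\log J$ have the same Taylor coefficients in $\kappa$.

Now fix a power of $\hbar$, and expand that coefficient of $\log J$ as a Laurent series in $Q$. The Laurent coefficients are holomorphic in $|\kappa|<2$. They agree to infinite order at $\kappa=0$ with the polynomial coefficients of $\log I$, and so they agree identically. In particular no negative power of $Q$ occurs. Put $\kappa=1$. By Proposition \ref{prop:Kont}(3), the shift to the critical point leaves $P$ unchanged and multiplies $R_\nu$ by $\prod_iz_i^{-k_i(\nu)}$. Together with \eqref{eq:discrete}, this gives \eqref{eq:saddle}.
\end{proof}

\subsection{Analytic continuation and the proof of the main theorem}
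For $(z,b)\in\cB$, define
\begin{equation}\label{eq:T}
\cT_\nu=\Omega^\ell\,e^{3\sigma\hbar|\rho|^2/2}\,\big\langle e^{U+P}R_\nu\big\rangle_A .
\end{equation}
Let $\cF_m$ be the span of the products of at most $m$ of the functions
\[
(1-z_i)^{-1},\qquad(1-b_iz_i)^{-1},\qquad(A^{-1})_{ij}.
\]
These functions are regular on $\cB$ and do not depend on $N$. We put $\cF_m=0$ for $m<0$.

\begin{lemma}\label{lem:degree}
The coefficient of $\hbar^w$ in $\cT_\nu$ lies in $\cF_{7w}$. So does the coefficient of $\hbar^wp_\mu$ in $\log\sum_\nu\cT_\nu\mathbf s_\nu$.
\end{lemma}

\begin{proof}
A term of $U$, $P$ or $R_\nu$ of degree $m$ in $X$ and weight $w$ satisfies $m\le6w$. In Wick's rule it accounts for $m/2$ entries of $A^{-1}$. The coefficients of $P$ and $R_\nu$ are constants. The coefficient of the $(k,m)$ term of $U$ lies in $\cF_{2k+m-1}$, because $\Li_{-j}(z)$ is a polynomial of degree $j+1$ in $(1-z)^{-1}$. For this term, $2k+m-1+m/2=w+m\le7w$. Weights add under multiplication, which proves the first claim. The second follows because $\cT_\emptyset=1+O(\hbar)$.
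\end{proof}

\begin{lemma}\label{lem:spread}
Let $c$ be a positive integer and let $f_h\in\cF_{c(h+1)}$ for $h\ge0$. If $\sum_hf_ht^h$ is the Taylor series in $t$ of a function holomorphic near one point of $\cB\times\{0\}$, then it converges to a holomorphic function on a neighborhood of $\cB\times\{0\}$.
\end{lemma}

\begin{proof}
There is a polynomial $\mathsf q$ without zeros on $\cB$ which clears the denominators in $\cF_1$. Then $\mathsf q^{c(h+1)}f_h$ is a polynomial of degree $O(h+1)$, bounded by $C^{h+1}$ on a fixed small polydisk. Cauchy's estimates bound its Taylor coefficients at the center by $C_1^{h+1}$. Hence it is bounded by $C_2^{h+1}$ on any given compact set. The same then holds for $f_h$ on compact subsets of $\cB$.
\end{proof}

With $V$ as in \eqref{eq:V}, the explicit terms in Theorem \ref{thm:main} are
\begin{equation}\label{eq:E}
\begin{aligned}
E_0&=t\Big(V+\frac{\ell\pi^2}6\Big)-\frac{t^2}2\log\Big(\det A\prod_iQ_i\Big)-t^3\Big(\frac{\bar\La+\sigma}8+\frac\ell{12}\Big),\\
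E_1&=t\Big(\frac\sigma8+\frac\ell{24}\Big).
\end{aligned}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:GW}, we have $F^\cX_g=F'_g+\sum_aC_g(t_a)$, and $F^\cX_{g,\mu}=F'_{g,\mu}$ for $\mu\ne\emptyset$. So (1) follows from Corollary \ref{cor:conv}.

On the large radius branch, define
\[
G_g=F'_g+\sum_i\big(C_g(s_i+t)-C_g(s_i)\big)-E_g,\qquad G_{g,\mu}=F'_{g,\mu}/y^\mu\quad(\mu\ne\emptyset).
\]
The two formulas in (2) then hold. By Corollary \ref{cor:conv}, each $G_{g,\mu}$ is holomorphic near $(z,b,0)$ whenever $0<b_i<1$ and the $Q_i$ are small and positive.

Substitute the definition of $\Pi$ in \eqref{eq:saddle}, and use $3\hbar|\rho|^2/2=(t^3\hbar^{-2}-t)/8$. We get
\[
Z'_\nu=e^{E_0/\hbar^2+E_1}\prod_i\frac{\cM(s_i)}{\cM(s_i+t)}\cdot y^\nu\,\cT_\nu .
\]
Hence, for every $N$,
\begin{equation}\label{eq:GT}
\log\sum_\nu\cT_\nu\,\mathbf s_\nu=\sum_{g,\mu}\frac{\hbar^{2g-2+n}}{n!}\,G_{g,\mu}(z,b,N\hbar)\,p_\mu .
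\end{equation}
We have proved this coefficient by coefficient for real $b$, and it extends to nearby complex $b$ by analyticity.

Write $G_{g,\mu}=\sum_hG_{g,\mu,h}t^h$. By \eqref{eq:GT} and Lemma \ref{lem:degree}, the polynomial
\[
\sum_{2g-2+n+h=w}G_{g,\mu,h}\,N^h
\]
takes values in the vector space $\cF_{7w}$ at all positive integers $N$. By interpolation its coefficients lie in $\cF_{7w}$. Thus $G_{g,\mu,h}\in\cF_{7(2g-2+n+h)}$ is rational, and Lemma \ref{lem:spread} completes the proof of (2).

Each coefficient of \eqref{eq:GT} is now an identity of rational functions, so \eqref{eq:GT} holds on all of $\cB$. At $b=(1,\dots,1)$, formulas \eqref{eq:A} and \eqref{eq:U} give
\[
A=-\La,\qquad U=0 .
\]
Since $\det\La\ne0$, the point $(z,b)$ lies in $\cB$ for all $z\in(\bC\setminus\{0,1\})^\ell$. There \eqref{eq:T} is the same as \eqref{eq:LMO}, that is, $\cT_\nu=Z^M_\nu$. This proves (3).

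Finally, the complement of a hypersurface in a connected complex manifold is connected. So there is a path in $\cB$ from the large radius branch to a point with $s=0$, along which $\operatorname{Re}s_i>0$ except at the end. For small $t>0$, the formulas in (2) continue the potentials along this path. At $s=0$, any branch of $\Li_2(b_iz_i)-\Li_2(z_i)$ is an affine function of $x_i$, and $\log Q+\La x$ is constant. So $E_0$ becomes a cubic polynomial in $t$ and the $\log Q_i$, and \eqref{eq:duality} follows.
\end{proof}

\begin{example}
Let $L$ be a knot with framing $p\ne0$, and let $a_2$ be the second coefficient of its Conway polynomial. Up to weight one, $P$ differs from the series of the $p$-framed unknot by $-a_2(N\tr X^2-(\tr X)^2)$. The expectation of this term is $-a_2\hbar(N^3-N)/A$. So the coefficient of $t^3$ in $F'_0$ differs from that of the unknot by
\[
-\frac{a_2}A=\frac{a_2\,(1-z)(1-bz)}{p\,(1-z)(1-bz)-z(1-b)},\qquad Q=\frac{z^p(1-z)}{1-bz}.
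\]
On the large radius branch this is the series $-a_2(1-b)Q+O(Q^2)$, whose coefficients are combinations of genus zero Gromov--Witten invariants. At $b=1$ it equals $a_2/p$, the term in the surgery formula for the Casson--Walker invariant.
\end{example}

\begin{thebibliography}{99}

\bibitem{AKMV} M. Aganagic, A. Klemm, M. Mari\~no, C. Vafa, \emph{Matrix model as a mirror of Chern--Simons theory}, JHEP 02 (2004), 010.

\bibitem{AMV} M. Aganagic, M. Mari\~no, C. Vafa, \emph{All loop topological string amplitudes from Chern--Simons theory}, Comm. Math. Phys. 247 (2004).

\bibitem{AL} J. Asplund, Y. Li, \emph{Persistence of unknottedness of clean Lagrangian intersections}, arXiv:2501.09110.

\bibitem{BGRT} D. Bar-Natan, S. Garoufalidis, L. Rozansky, D. Thurston, \emph{The \AA rhus integral of rational homology 3-spheres I, II, III}, Selecta Math. 8 (2002) and 10 (2004).

\bibitem{BL} D. Bar-Natan, R. Lawrence, \emph{A rational surgery formula for the LMO invariant}, Israel J. Math. 140 (2004), 29--60.

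\bibitem{BLT} D. Bar-Natan, T. L\^e, D. Thurston, \emph{Two applications of elementary knot theory to Lie algebras and Vassiliev invariants}, Geom. Topol. 7 (2003), 1--31.

\bibitem{BC} E. Bender, E. Canfield, \emph{The asymptotic number of rooted maps on a surface}, J. Combin. Theory Ser. A 43 (1986).

\bibitem{BRS} P. Borhade, P. Ramadevi, T. Sarkar, \emph{$U(N)$ framed links, three-manifold invariants, and topological strings}, arXiv:hep-th/0306283.

\bibitem{BB} G. Borot, A. Brini, \emph{Chern--Simons theory on spherical Seifert manifolds, topological strings and integrable systems}, Adv. Theor. Math. Phys. 22 (2018).

\bibitem{BEHWZ} F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki, E. Zehnder, \emph{Compactness results in symplectic field theory}, Geom. Topol. 7 (2003).

\bibitem{BGST} A. Brini, L. Griguolo, D. Seminara, A. Tanzini, \emph{Chern--Simons theory on $L(p,q)$ lens spaces and Gopakumar--Vafa duality}, arXiv:0809.1610.

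\bibitem{DFG} D.-E. Diaconescu, B. Florea, A. Grassi, \emph{Geometric transitions, del Pezzo surfaces and open string instantons}, Adv. Theor. Math. Phys. 6 (2002).

\bibitem{ES1} T. Ekholm, V. Shende, \emph{Skeins on branes}, arXiv:1901.08027.

\bibitem{ES2} T. Ekholm, V. Shende, \emph{Counting bare curves}, arXiv:2406.00890.

\bibitem{ES3} T. Ekholm, V. Shende, \emph{Colored HOMFLYPT counts holomorphic curves}, arXiv:2101.00619.

\bibitem{FP} C. Faber, R. Pandharipande, \emph{Hodge integrals and Gromov--Witten theory}, Invent. Math. 139 (2000).

\bibitem{FLM} B. Fang, Z. Lan, J. Ma, \emph{Involution-equivariant topological recursion and mirror symmetry for the affine binary dihedral Calabi--Yau threefold}, arXiv:2607.07355.

\bibitem{GLM} S. Garoufalidis, T. L\^e, M. Mari\~no, \emph{Analyticity of the free energy of a closed 3-manifold}, SIGMA 4 (2008), 080.

\bibitem{GSWZ} S. Garoufalidis, P. Scholze, C. Wheeler, D. Zagier, \emph{The Habiro ring of a number field}, arXiv:2412.04241.

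\bibitem{GV} R. Gopakumar, C. Vafa, \emph{On the gauge theory/geometry correspondence}, Adv. Theor. Math. Phys. 3 (1999).

\bibitem{Laz} L. Lazzarini, \emph{Relative frames on $J$-holomorphic curves}, J. Fixed Point Theory Appl. 9 (2011).

\bibitem{LM} T. L\^e, J. Murakami, \emph{The universal Vassiliev--Kontsevich invariant for framed oriented links}, Compositio Math. 102 (1996).

\bibitem{LMO} T. L\^e, J. Murakami, T. Ohtsuki, \emph{On a universal perturbative invariant of 3-manifolds}, Topology 37 (1998).

\bibitem{MM} H. Morton, P. Manch\'on, \emph{Geometrical relations and plethysms in the Homfly skein of the annulus}, J. London Math. Soc. 78 (2008).

\bibitem{OV} H. Ooguri, C. Vafa, \emph{Knot invariants and topological strings}, Nuclear Phys. B 577 (2000).

\bibitem{STY} I. Smith, R. Thomas, S.-T. Yau, \emph{Symplectic conifold transitions}, J. Differential Geom. 62 (2002).

\bibitem{SW} I. Smith, M. Wemyss, \emph{Double bubble plumbings and two-curve flops}, Selecta Math. 29 (2023).

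\bibitem{Tu} V. Turaev, \emph{The Yang--Baxter equation and invariants of links}, Invent. Math. 92 (1988).

\bibitem{YZ} J. Yu, Z. Zong, \emph{Torus knots in Lens spaces, open Gromov--Witten invariants, and topological recursion}, arXiv preprint, 2023.

\end{thebibliography}

\end{document}
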